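# Finite (m−1)-measure for the singular set of area-minimizing currents mod 2Q

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Sigma\subset\mathbb R^d$ be a complete $C^{3,a_0}$ submanifold of dimension $m+n$, and let $\Omega\subset\mathbb R^d$ be open. Let $T$ be an $m$-dimensional representative mod $p$ that is area minimizing mod $p$ in $\Sigma\cap\Omega$ and has no boundary mod $p$ in $\Omega$.

**Known results.** De Lellis, Hirsch, Marchese and Stuvard [1,2] proved that $\dim_{\mathcal H}\operatorname{Sing}T\le m-1$. They proved the same bound for Dir-minimizing special $Q$-valued maps [1, Theorem 10.2]. For odd $p$ they showed that $\operatorname{Sing}T$ is rectifiable with locally finite $\mathcal H^{m-1}$ measure. They conjectured that this also holds for even $p$ [2, Conjecture 1.11], and recorded it as known for $p=2$, and for $p=4$ in codimension one.

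The fine structure in codimension one was developed in [3,4,5]. The strongest general result is due to De Lellis, Minter and Skorobogatova [6]: $\operatorname{Sing}T=\mathcal S\cup\mathcal R$, where $\mathcal S$ is an $(m-1)$-dimensional $C^{1,\beta}$ submanifold and $\mathcal R$ is countably $(m-2)$-rectifiable. This settles rectifiability. It does not bound the measure of $\mathcal S$ near $\mathcal R$, which contains the flat singular points. For two-dimensional hypersurfaces, the structure near flat points is determined in [7]. A recent preprint [8] extends the dimension bound to Euclidean stationary integral varifolds.

**New results.** Let $p=2Q\ge4$ and $m\ge2$, and put $\Gamma=\Gamma(T)=\{\Theta(T,\cdot)\ge Q\}$. For a bounded set $A$ define
$$\mathcal P(A)=\sup\{t^{m-1}\#Y:\ 0<t\le1,\ Y\subset A\text{ is $t$-separated}\}.$$
If $\mathcal P(A)<\infty$, then $A$ has finite upper $(m-1)$-dimensional Minkowski content and finite $\mathcal H^{m-1}$ measure.

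**Theorem A (any dimension and codimension).** There is $\delta=\delta(m,n,d,p,a_0)\in(0,1)$ such that every $z\in\operatorname{Sing}T$ with $\Theta(T,z)<Q+\delta$ has a neighbourhood $U$ with
$$\mathcal P(\Gamma\cap U)<\infty,\qquad \mathcal H^{m-1}(\operatorname{Sing}T\cap U)<\infty. \tag{1}$$
In particular, (1) holds at every flat singular point. The remaining set $Z=\{\Theta\ge Q+\delta\}$ is relatively closed, $(m-2)$-rectifiable, and of locally finite $\mathcal H^{m-2}$ measure.

Let $\Theta_m$ be the least density of a nonflat perimeter-minimizing cone in $\mathbb R^{m+1}$. Thus $\Theta_m=\infty$ for $m\le6$.

**Theorem B (hypersurfaces).** If $n=1$, then (1) holds at every singular point of density less than $Q\Theta_m$. If also $m\le6$, then $\mathcal P(\operatorname{Sing}T\cap K)<\infty$ for every compact $K\subset\Omega$. Hence the conjecture of [2] holds for every $p$ for hypersurfaces of dimension at most six.

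**Theorem C (linear theory).** In all dimensions and codimensions, the singular set of a Dir-minimizing special $Q$-valued map has locally finite $\mathcal H^{m-1}$ measure.

We do not settle the conjecture at the points of $Z$ that Theorem B does not cover.

**Method.** Near a flat point we approximate $T$ by a graph with errors that are small relative to the *separation* of the sheets. The average-free part of this graph is then an almost minimizer of the Dirichlet energy. Its frequency gives a packing bound for the balls on which the excess stops decaying, and a compactness argument treats those balls.

Several ideas are borrowed. The stopping rule and smoothed frequency come from Almgren's theory in the form of [2,9]. Frequency pinching is used as in [10,11]. The compactness scheme is modelled on that of Han, Hardt and Lin [12].

## 2. Conventions and quoted results

Constants depend only on $m,n,d,p,a_0$ unless indicated. Balls in $\mathbb R^d$ are $\mathbf B$, and balls in $\mathbb R^m$ are $B$. The cylinder over $B_r(x)$ is $\mathbf C_r(x)$. The tangent plane of $T$ at $z$ is $T_z$, and planes are identified with orthogonal projections.

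Multivalued maps are special $Q$-valued in the sense of [1]. Their average is denoted by $\boldsymbol\eta$, and *centred* means of average zero. Squared norms include the sum over sheets. We pass to subsequences without comment. Replacing $\Sigma$ by $\Sigma\times\mathbb R$, we may assume $n\ge2$ until the proof of Theorem B.

We fix $a>0$ so large that, in the region considered, $a\Sigma$ has second fundamental form at most $1$ and is a graph of $C^{3,a_0}$ norm at most $1$ over the unit ball of each tangent plane. Rescaling $\mathbf B_r$ to $\mathbf B_1$ replaces $a$ by $ar$. Put
$$E(q,r)=\min_\pi r^{-m}\int_{\mathbf B_r(q)}|T_z-\pi|^2\,d\|T\|.$$

**(P0) Standard facts** ([2], [6, §2], [13]). We use compactness of minimizers, with convergence of varifolds and supports, and the monotonicity formula, whose error term is $O(a^2r^2)$. We use Allard's interior bounds for the sup height and the tilt in terms of the $L^2$ height and $a$.

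Off $\Gamma$, $T$ is an area-minimizing integral current, so $\dim(\operatorname{Sing}T\setminus\Gamma)\le m-2$. A minimizing cone invariant in $m-1$ directions is a plane of multiplicity at most $Q$ or an open book of density $Q$. An *open book* is a nonplanar union of at most $p$ half-planes, called pages, with a common boundary, called the spine.

**(P1) Lipschitz approximation** [2, Part 2]. Suppose $T$ has no boundary in $\mathbf C_{4r}$, projects with degree $Q$ mod $p$, and has mass ratio there close to $Q$. Then there is a $C$-Lipschitz map on $B_{3r}$ with graph in $\Sigma$. The graph equals $T$ mod $p$ over the set of points $x$ such that
$$\|T\|(\mathbf C_s(x'))\le(Q+\tfrac12)|B_s|\quad\text{whenever }x\in B_s(x')\subset B_{4r}.$$

**(P2) Strong approximation** [2, Part 2, with the nonoriented excess]. There is $\gamma\in(0,\frac12)$ with the following property. Suppose $T$ has no boundary in $\mathbf C_{4r}$, has degree $Q$, and has mass less than $(Q+\frac12)|B_{4r}|$ there. Suppose also that
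$$\tau=r^{-m}\int_{\mathbf C_{4r}}|T_z-\mathbb R^m|^2d\|T\|+a^2r^2$$
is small. Then $\|T\|(\mathbf C_r)\le(Q+C\tau)|B_r|$. Outside a set of fibres carrying mass at most $C\tau^{1+\gamma}r^m$, the current in $\mathbf C_r$ is the graph of a $C\tau^\gamma$-Lipschitz map. The oscillation of this map is at most $C(\text{height of }T+\tau^{1/2}r)$.

**(P3) Decay to open books** [6, Theorem 2.6]. Let
$$e(q,r)=\min_{\pi\subset T_q\Sigma}r^{-m-2}\int_{\mathbf B_r(q)}\operatorname{dist}^2(z,q+\pi)\,d\|T\|.$$
Let $b(q,r)$ be the infimum, over open books $S\subset q+T_q\Sigma$ with spine through $q$, of
$$r^{-m-2}\Big(\int_{\mathbf B_r(q)}\operatorname{dist}^2(z,S)\,d\|T\|+\int_{S'\cap\mathbf B_r(q)}\operatorname{dist}^2(z,\operatorname{spt}T)\,d\mathcal H^m\Big).$$
Here $S'$ is $S$ minus the $c(m)r$-neighbourhood of its spine. There are $\varepsilon_0,r_0\in(0,\frac12]$ with the following property. Suppose $q\in\Gamma$, $\mathbf B_{7\sqrt m r}(q)\subset\Omega$, $ar$ is small, and $\mathbf B_r(q)$ has mass ratio at most $Q+\frac14$. Then
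$$\varepsilon_0^{-2}a^2r^2\le b(q,r)<\varepsilon_0^2e(q,r)\quad\Longrightarrow\quad b(q,r_0r)\le\tfrac14b(q,r).$$

**(P4) Finite order of vanishing** [2, Part 4]. There is $\delta_2>0$ with the following property. Let $0$ be a singular point of density $Q$ with $E(0,r)=O(r^{\alpha'})$ for some $\alpha'>2-2\delta_2$, and let $\pi$ be the tangent plane there. Then there are a $C^3$ center manifold $\mathcal M$ tangent to $\pi$, a Lipschitz normal approximation $\mathcal N$, radii $r_i\to0$, and $J<\infty$ such that:

- $T$ and the graph of $\mathcal N$ differ in $\mathbf B_{r_i}$ by mass $o(r_i^m)$;
- the quadratic mean $h_i$ of $|\mathcal N|$ on $\mathcal M\cap\mathbf B_{r_i}$ satisfies $r_i^{J-1}\le h_i=o(r_i)$;
- $\mathcal N(\exp(r_i\,\cdot))/h_i$ converges in $L^2$ to a nonzero centred map.

This is the blow-up theorem of [2] in the case of finitely many intervals of flattening. The lower bound on $h_i$ is the integrated form of its frequency bound. Our hypothesis forces this case: with the normalization in [7, §3], an interval of flattening can end at $s>0$ only if $E(0,Cs)\ge cs^{2-2\delta_2}$. The same deduction is used in [4,7].

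We use the following consequence. There is $c>0$ such that, for each $L$, all large $i$, and every $L$-Lipschitz $\varphi:\pi\to\pi^\perp$,
$$\|T\|\big(\{(x,y)\in\mathbf B_{r_i}:|y-\varphi(x)|>r_i^J\}\big)>cr_i^m. \tag{2}$$
Indeed, a fixed proportion of the normal fibres contain two points of $T$ at distance at least $ch_i$. These are almost vertically aligned, so they cannot both lie within $r_i^J$ of the graph of $\varphi$.

**(P5) Linear theory** [1, §§6–10]. Minimizers are continuous and satisfy the inner and outer variation identities. Bounded sequences of minimizers converge strongly on compact sets. A nonzero centred minimizer $u$ on a ball vanishes on no open set and has monotone frequency.

By Almgren's stratification, at $\mathcal H^{m-1}$-a.e. zero of $u$ some tangent function depends on one variable. The inner variation makes its energy density constant. Thus it is linear on each side of a hyperplane, and the frequency at that point is $1$.

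**(P6) Discrete Reifenberg theorem** [14, Theorem 1.1], extending [10]. Let $\mu=\sum r_x^{m-1}\delta_x$ for disjoint balls $B_{r_x}(x)\subset B_2$ in a Euclidean space. Put
$$\beta^2(y,r)=\inf_V r^{-m-1}\int_{B_r(y)}\operatorname{dist}^2(x,V)\,d\mu,$$
with the infimum over affine $(m-1)$-planes. If $\int_{B_s(z)}\int_0^s\beta^2(y,r)\frac{dr}r\,d\mu(y)\le J s^{m-1}$ for all $B_s(z)\subset B_2$, then $\mu(B_1)\le C\max(1,J^{1/2})$.

We will also use an elementary fact three times:

> (★) A finite measure whose upper $(m-1)$-density is everywhere finite vanishes on $\mathcal H^{m-1}$-null sets.

### Pinched and slow balls

Put $\kappa=4/(2+\gamma)$, and fix $\alpha$ with $\max(\kappa,2-2\delta_2)<\alpha<2$. A small constant $\theta$ will be fixed in Lemma 9 and Proposition 15. A ball $\mathbf B_r(q)$ with $q\in\Gamma$ is **slow** if
$$E(q,\theta r)>\theta^\alpha\big(E(q,r)+(ar)^\alpha\big).$$

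A ball $\mathbf B_r(z)$ is **$\delta$-pinched** if $ar\le\delta$, $\mathbf B_{r/\delta}(z)\subset\Omega$, and every ball inside $\mathbf B_{r/\delta}(z)$ has mass ratio at most $Q+\delta$. Sub-balls inherit this property.

Suppose $q_k\in\Gamma(T_k)$ and $\mathbf B_{r_k}(q_k)$ is $\delta_k$-pinched with $\delta_k\to0$. By monotonicity, the rescaled currents converge to a minimizing cone of density $Q$, whose points of density $Q$ form its spine. We speak of the *flat case* if this cone is a plane.

A **counting measure of mesh $t$** is $t^{m-1}\sum_{q\in Y}\delta_q$, where $Y\subset\Gamma$ is finite and $t$-separated.

## 3. Two tools

**Lemma 1.** There is $\delta_1>0$ with the following property. Let $\{B_{r_x}(x)\}_{x\in Y}$ be finitely many disjoint balls, with $D=\operatorname{diam}Y>0$. Let $V_x\ge0$ satisfy $\int_{r_x}^{4D}V_x\,dr/r\le\delta_1$. Suppose that, whenever $y\in Y$, $r\le4D$, and $B_r(y)$ contains two points of $Y$, some $(m-1)$-plane $V$ satisfies
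$$\operatorname{dist}^2(x,V)\le r^2V_x(r)\qquad\text{for all }x\in Y\cap B_r(y).$$
Then $\sum r_x^{m-1}\le CD^{m-1}$.

*Proof.* Let $\mu=\sum r_x^{m-1}\delta_x$ and
$$\mathfrak M=\sup\{r^{1-m}\mu(B_r(y)):y\in Y,\ r_y\le r\le2D\}<\infty. \tag{3}$$
Any ball of radius $s$ containing two atoms has measure at most $\mathfrak M(2s)^{m-1}$. By hypothesis,
$$\beta^2(y,r)\le r^{1-m}\int_{B_r(y)}V_x(r)1_{r\ge r_x}\,d\mu(x).$$
By Fubini, the double integral in (P6) is at most $\delta_1\mathfrak M\mu(B_{2s}(z))$. It vanishes unless $B_{2s}(z)$ contains two atoms. So (P6) applies to $\mu$ restricted to each ball in (3), with $J=C\delta_1\mathfrak M^2$. Hence $\mathfrak M\le C\max(1,\delta_1^{1/2}\mathfrak M)$, and $\mathfrak M\le C$ for small $\delta_1$. ∎

**Lemma 2.** Let $\tau_k\to0$, $a_k^2=o(\tau_k)$, and let $P_k\to0$ be matrices. Suppose the minimizers $T_k$ agree with the graphs of uniformly Lipschitz maps $g_k$ over sets $G_k\subset B_R$. Assume that:

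- $|B_R\setminus G_k|$ and the mass of $T_k$ over $B_R\setminus G_k$ are $o(\tau_k)$;
- $|Dg_k-P_k|\to0$ uniformly on $G_k$;
- $\int_{B_R}|Dg_k-P_k|^2=O(\tau_k)$.

Then, for suitable constants $c_k$, the functions $v_k(\xi)=\tau_k^{-1/2}(\boldsymbol\eta\circ g_k(\xi)-P_k\xi-c_k)$ subconverge strongly in $W^{1,2}_{\rm loc}(B_R)$ to a harmonic function.

*Proof.* Let $\mathcal J$ be the Euclidean area integrand. Test the first variation with $(0,\varphi(\xi))$ and expand $D\mathcal J$ at $P_k$. For compactly supported $\varphi$ this gives
$$\tau_k^{1/2}\Big|\int D^2\mathcal J(P_k)[Dv_k,D\varphi]\Big|\le C\int_{G_k}|Dg_k-P_k|^2|D\varphi|+o(\tau_k)\operatorname{Lip}\varphi+Ca_k\|\varphi\|_{L^1}.$$
By mollification, Lipschitz $\varphi$ are allowed. Since $D^2\mathcal J(P_k)\to\mathrm{Id}$, the weak limit $v$ is harmonic.

Now take $\varphi=\tau_k^{1/2}\zeta(v_k-v)$ for a cutoff $\zeta$. The functions $\tau_k^{1/2}v_k$ are uniformly Lipschitz and tend to zero uniformly. So $D\varphi$ is bounded and tends to zero uniformly on $G_k$. The right side is therefore $o(\tau_k)$, which gives $\int\zeta|D(v_k-v)|^2\to0$. ∎

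## 4. A uniform bound near open books

Put
$$\mathscr R(q,r)=\frac{\max\{b(q,r),\varepsilon_0^{-2}a^2r^2\}}{e(q,r)}.$$

**Lemma 3.** There are $\eta,c>0$ such that, if $q\in\Gamma$, $\mathbf B_r(q)$ is $\eta$-pinched and $\mathscr R(q,r)\le\eta$, then:

(a) $\frac34\le e(q,s)/e(q,r)\le\frac43$ for $r_0^2r\le s\le r$;

(b) every affine open book $S$ with spine disjoint from $\mathbf B_{2r}(q)$ satisfies
$$r^{-m-2}\int_{\mathbf B_r(q)}\operatorname{dist}^2(z,S)\,d\|T\|\ge c\,e(q,r).$$

*Proof.* Take a contradicting sequence with $q=0$, $r=1$ and $\eta,c\to0$.

In the nonflat case, $e(0,s)$ converges to a positive constant independent of $s$, which gives (a). Limits of the pages in (b) are equal or disjoint in $\mathbf B_1$. Their union therefore cannot contain a nonflat cone there, which gives (b).

In the flat case, write $e=e(0,1)$ and stretch the directions normal to the optimal plane $\pi$ by $e^{-1/2}$. On compact subsets of $\mathbf B_1$, Allard's bound gives
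$$\operatorname{dist}(\cdot,\pi)\le C\operatorname{dist}(\cdot,\operatorname{spt}T)+Ce^{1/2}.$$
By the second term of $b$, the pages of a nearly optimal book have slope $O(e^{1/2})$. Thus the stretched books converge. By the first term of $b$, the stretched measures $\|T\|\llcorner\mathbf B_1$ converge, together with their second moments, to a measure supported on the limit book.

By (P2) and Allard's tilt bound, this limit is locally the graph measure of a $Q$-valued $W^{1,2}$ map $U$. Distinct pages are disjoint off the spine, so their multiplicities are constant. Hence $U$ is $1$-homogeneous. Therefore $e(0,s)/e$ converges to
$$\min_{L\text{ linear}}s^{-m-2}\int_{B_s}|U-L|^2,$$
which is independent of $s$ and equals $1$. This proves (a).

In (b), the stretched pages that do not converge to affine graphs over $B_1$ contribute only sets with null projection. The others converge to equal or disjoint graphs, because their differences vanish on a hyperplane that misses $B_{3/2}$. If (b) failed, the connected graph of $U$ would lie in one plane. This contradicts the value $1$ above. ∎

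**Proposition 4.** There is $\eta_0>0$ with the following property. Let $A\subset\Gamma$ have diameter at most $r/16$. Suppose $\mathbf B_r(q)$ is $\eta_0$-pinched and $\mathscr R(q,r)\le\eta_0$ for all $q\in A$. Then $\mu(A)\le Cr^{m-1}$ for every counting measure of mesh $t\le r$.

*Proof.* Take $r=1$ and fix $q\in A$. We construct radii $s_0=1$ and $s_{j+1}\in[r_0^2s_j,r_0s_j]$ with $\mathscr R(q,s_j)\le3^{-j}\eta_0$.

If $b(q,s)<\varepsilon_0^{-2}a^2s^2$ on all of $[r_0s_j,s_j]$, put $s_{j+1}=r_0s_j$. Otherwise let $s$ be the largest radius in that interval at which this inequality fails. Since $b$ is continuous in the radius, either $s=s_j$ or equality holds at $s$. Apply (P3) at $s$ and put $s_{j+1}=r_0s$. In both cases the numerator of $\mathscr R$ drops by a factor of at least $4$, and Lemma 3(a) completes the step.

Lemma 3(a) also gives
$$e(q,s)\ge c\,(s/s')\,e(q,s')\qquad\text{for }s\le s'\le1.$$

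Let $S$ be a nearly optimal book at $(q,s_j)$. Let $q'\in A\cap\mathbf B_{s_j/4}(q)$ have distance $\ell>0$ from its spine. Allard's bound gives $e(q,s_j/2)\le Ce(q',s_j)+Ca^2s_j^2$, so $e(q',s_j)\ge ce(q,s_j)$. Choose a radius $s\in[r_0^2\ell/2,\ell/2]$ from the sequence belonging to $q'$. Lemma 3(b) yields
$$c\,(s/s_j)\,e(q,s_j)\le e(q',s)\le C(s_j/s)^{m+2}b(q,s_j).$$
Thus $(\ell/s_j)^{m+3}\le C3^{-j}\eta_0$. For small $\eta_0$, Lemma 1 therefore applies with $r_x=t/2$ and $V_x(s)=C(\eta_0s)^{c}$. ∎

## 5. Approximation relative to the separation of the sheets

Fix a large constant $R_0$ that leaves room for all the fixed multiples of radii used below. Sections 5–7 assume the following, for small $\varepsilon$.

> **(F$_\varepsilon$)** $0\in\Gamma$; $\mathbf B_{R_0}$ is $\varepsilon$-pinched; $T_0\Sigma=\mathbb R^m\times\mathbb R^n$; $a\le\varepsilon^2$; and $E_0:=\int_{\mathbf B_{R_0}}|T_z-\mathbb R^m|^2d\|T\|\le\varepsilon^2$.

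As $\varepsilon\to0$, $T$ converges to $Q[\![\mathbb R^m]\!]$. We truncate all cylinders to $\mathbf B_{R_0}$. The projection has degree $Q$ mod $2Q$, so the mass over any set $A$ is at least $Q|A|$.

Write $\Sigma$ as the graph of $\Psi$. By (P1), $T$ agrees over a set $K$ with the graph of a $C$-Lipschitz map $\hat f=(f,\Psi(\cdot,f))$. Put
$$w=f\ominus\boldsymbol\eta\circ f,\qquad \tau(r)=\varepsilon r^\kappa,\qquad\omega(r)=\tau(r)^{\gamma/4}.$$
The centred part $\hat w$ of $\hat f$ satisfies $|\hat w|\le C|w|$ and $|D\hat w|\le C|Dw|+Ca|w|$. The choice of $\kappa$ gives
$$\tau(r)^{1+\gamma}\le\omega(r)^2\min\{\tau(r),r^2\}\qquad(r\le1). \tag{4}$$

Let $\operatorname{tilt}(x,r)=\min_\pi r^{-m}\int_{\mathbf C_r(x)}|T_z-\pi|^2d\|T\|$. Let $\operatorname{ht}(x,r)$ be the vertical oscillation of $\operatorname{spt}T\cap\mathbf C_r(x)$. Fix a small constant $\lambda$, as required in Lemma 5. For $x\in B_{10}$, let $\rho(x)$ be the largest dyadic $r\le1$ with
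$$\operatorname{tilt}(x,r)\ge\tau(r)\quad\text{or}\quad\operatorname{ht}(x,r)\ge\lambda r, \tag{5}$$
and let $\rho(x)=0$ if there is none. Put
$$\sigma(x)=\max\{\rho(x'):|x-x'|\le\rho(x')\}\ge\rho(x).$$
Then $\sup\sigma\to0$ as $\varepsilon\to0$. For $r\ge\rho(x)$ we have $\operatorname{tilt}(x,r)\le C\tau(r)$ and $\operatorname{ht}(x,r)\le2\lambda r$.

Comparing optimal planes at consecutive scales shows that they are graphs of matrices $P(x,r)$ with
$$|P(x,r)|\le C\varepsilon^{1/2},\qquad |P(x,r)-P(x',s)|\le C\tau(r)^{1/2} \tag{6}$$
whenever $\rho(x)\le r$, $\rho(x')\le s\le r$ and $|x-x'|\le r$. Put $P_x=P(x,\sigma(x))$, understood as a limit if $\sigma(x)=0$. Radii below are always positive.

**Lemma 5.** If $\rho(x)\le r\le10$, there is $G_{x,r}\subset K\cap B_{5r}(x)$ on which $|D\hat f-P(x,r)|\le C\tau(r)^\gamma$. The mass of $T$ over $B_{5r}(x)\setminus G_{x,r}$ is at most $C\tau(r)^{1+\gamma}r^m$. Moreover, $\{\rho=0\}\subset K$.

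*Proof.* Apply (P2) over the graph of $P(x,r)$, at a fixed multiple of $r$. The degree is $Q$ by homotopy. The mass hypothesis follows from pinching and the height bound, if $\lambda$ is small.

For small $\lambda$, [1, Proposition 15.2] rewrites the resulting graph over $B_{10r}(x)$, with slopes within $C\tau(r)^\gamma$ of $P(x,r)$. It differs from $T$ by mass at most $C\tau(r)^{1+\gamma}r^m$.

In particular, the nonnegative excess measure $A\mapsto\|T\|(A\times\mathbb R^{d-m})-Q|A|$ is $o(s^m)$ on $B_{10s}(x)$ as $\varepsilon\to0$, uniformly in $s\ge\rho(x)$. This proves the last assertion. It also shows that a point of $B_{5r}(x)$ can fail to lie in $K$ only because of a ball of radius less than $r$. At such a point, the maximal function of the projected error mass exceeds $\frac14$. The weak type inequality gives $|B_{5r}(x)\setminus K|\le C\tau(r)^{1+\gamma}r^m$. Removing also the projection of the set where $T$ and the graph differ gives $G_{x,r}$. ∎

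**Lemma 6.** Let $\rho=\rho(x)>0$. If the first alternative of (5) holds at $\rho$, then $\int_{B_\rho(x)\cap K}|Dw|^2\ge c\tau(\rho)\rho^m$. If the second holds, then $\int_{B_\rho(x)\cap K}|w|^2\ge c\rho^{m+2}$.

*Proof.* Take a contradicting sequence with $\varepsilon,c\to0$, so that $\rho\to0$. Rescale $B_\rho(x)$ to $B_1$, and write $\tau=\tau(\rho)$ and $P=P(x,\rho)$.

In the first case, Lemma 5 and (6) let us apply Lemma 2 on every $B_R$. The limit $v$ is entire and harmonic, with $\int_{B_R}|Dv|^2\le CR^{m+\kappa}$ for $R\ge1$. Since $\kappa<2$, it is affine. Comparing with the plane of slope $P+\tau^{1/2}Dv$ gives
$$\tau\le\operatorname{tilt}(x,\rho)\le C\int_{B_1\cap K}|Dw|^2+o(\tau)=o(\tau),$$
a contradiction.

In the second case, the rescaled maps $\hat f$ converge uniformly to a constant $Q$-point, after vertical translations. By Lemma 5 and monotonicity, the supports of the currents converge to its graph. Two of its values are thus at distance at least $\lambda$. So $|w|$ is bounded below by a fixed multiple of $\lambda$ on $B_1$, again a contradiction. ∎

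**Lemma 7.** If $x\in B_1$ and $\sigma(x)\le r\le8$, there is $G\subset K\cap B_r(x)$ on which $|D\hat f-P_x|\le C\omega(r)^2$, and
$$\|T\|\big((B_r(x)\setminus G)\times\mathbb R^{d-m}\big)\le C\omega(r)^2\int_{B_{2r}(x)\cap K}(|Dw|^2+|w|^2).$$

*Proof.* By the definition of $\sigma$, we have $\rho\le r$ on $B_r(x)$. By Vitali's lemma there are disjoint balls $B_{\rho_j}(x_j)$, with $x_j\in B_r(x)$ and $\rho_j=\rho(x_j)$, whose fivefold enlargements cover $B_r(x)\cap\{\rho>0\}$.

Let $G$ be the part in $B_r(x)$ of $\{\rho=0\}\cup\bigcup_jG_{x_j,\rho_j}$, minus a null set. The slope bound follows from Lemma 5 and (6), using Lebesgue differentiation on $\{\rho=0\}$. The remaining mass is at most $C\sum_j\tau(\rho_j)^{1+\gamma}\rho_j^m$. Now apply (4), Lemma 6 and disjointness. ∎

Let $X$ be the set of $x\in B_1$ that lie below a point $q\in\Gamma\cap\mathbf B_{R_0}$. The next lemma is a form of the Hardt–Simon inequality.

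**Lemma 8.** Let $x\in X$. Let $(r,\tau,\pi)$ be either $(r,\tau(r),\operatorname{graph}P(x,r))$ with $\sigma(x)\le r\le8$, or $(20,E_0+a^2,\mathbb R^m)$.

(a) On $\operatorname{spt}T\cap\mathbf C_r(x)$ we have $\operatorname{dist}(z,q+\pi)\le C\tau^{1/2}r$.

(b) Along a sequence with $\varepsilon\to0$, suppose $h^2\ge c\tau r^2$ and $w(x+r\,\cdot)/h$ converges weakly in $W^{1,2}$ near $0$ to a nonzero minimizer $u$. Then $u$ has frequency at least $1$ at $0$.

*Proof.* By (P2), $\mathbf B_{4r}(q)$ has mass ratio at most $Q+C\tau$. Since $\Theta(T,q)\ge Q$, monotonicity gives
$$\int_{\mathbf B_{4r}(q)}\frac{|(z-q)^\perp|^2}{|z-q|^{m+2}}\,d\|T\|\le C\tau. \tag{7}$$
Also $\operatorname{dist}(z,q+\pi)\le|(z-q)^\perp|+|z-q||T_z-\pi|$. Allard's height bound now gives (a).

Let $z_i$ be the points of the graph over $\xi\in K$. Subtracting the average gives
$$|w(\xi)-Dw(\xi)(\xi-x)|^2\le C\sum_i|(z_i-q)^\perp|^2,$$
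and (a) gives $|z_i-q|\le2|\xi-x|+C\tau^{1/2}r$. By (7) and lower semicontinuity, $g=|u|$ satisfies
$$\int|g-\xi\cdot\nabla g|^2|\xi|^{-m-2}\,d\xi<\infty$$
near $0$. Integrate $\partial_s(g/s)$ along rays and use Cauchy–Schwarz. The quadratic mean of $g$ on $\partial B_s$ is then $O(s|\log s|^{1/2})$, which proves (b). ∎

**Lemma 9.** If $\theta$ is small, and then $\varepsilon$ is small, the following holds. For $x\in X$ with $s=\sigma(x)>0$,
$$\int_{B_{2s}(x)}|Dw|^2\ge c\tau(s)s^m,$$
and $\mathbf B_{6s/\theta}(q)$ is slow.

*Proof.* Choose $x'$ with $|x-x'|\le s=\rho(x')$. Lemma 8(a) gives $\operatorname{ht}(x',s)\le C\varepsilon^{1/2}s<\lambda s$. So the first alternative of (5) holds at $x'$, and Lemma 6 gives the inequality.

It also follows that $E(q,6s)\ge c\tau(s)$. For $R=6s/\theta$ we have
$$E(q,R)+(aR)^\alpha\le C\tau(R)\le C\theta^{-\kappa}\tau(s).$$
Since $\alpha>\kappa$, the ball is slow for small $\theta$. ∎

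## 6. Almost minimality and frequency

**Lemma 10.** For each $x\in X$ there are matrices $A_x,B_x$, tending uniformly to the identity as $\varepsilon\to0$, with the following property. Put
$$u^x(\xi)=B_xw(x+A_x\xi),\qquad S(v,r)=\int_{B_r}(|Dv|^2+r^{-2}|v|^2),\qquad S_x(r)=S(u^x,r).$$
Let $\sigma(x)\le r\le1$, and let $v$ be a centred $L$-Lipschitz map equal to $u^x$ outside $B_r$. Then
$$\int_{B_r}|Du^x|^2\le\int_{B_r}|Dv|^2+C_L\Big(\omega(r)^2\big(S_x(5r)+S(v,r)\big)+\int_{B_r}|Dv|^3\Big). \tag{8}$$
Moreover, $|u^x|\le Cr$ on $B_r$, and
$$\int_{B_r}|Du^x|^3\le C\omega(r)^2S_x(5r),\qquad S_x(5r)\le C\tau(r)r^m. \tag{9}$$

*Proof.* The last three bounds follow from Lemmas 5, 7 and 8(a), together with the Lipschitz bound on $w$.

For (8), work first in the original coordinates, with a centred competitor $v$ for $w$ in $B_{2r}(x)$. Let $G$ be the set of Lemma 7 for this ball, and put $\bar f=\boldsymbol\eta\circ f$.

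Add to $T$ the graph of $\bar f\oplus v$, lifted to $\Sigma$, and subtract the graph of $\hat f$. By [1, Lemma 4.3] this is a competitor mod $p$. So the area of the graph of $\hat f$ exceeds that of the new graph by at most $C\omega^2S_x(5r)$.

Let $F(\xi,y,P)$ be the area integrand of lifted graphs. On bounded sets, $|F_{yy}|+|F_{yP}|\le Ca$. Also $F_{PP}$ is $C$-Lipschitz in $P$ and $Ca$-Lipschitz in $(\xi,y)$. Since $\sum_iv_i=0$, the linear Taylor terms cancel. Using $ar\le\omega^2$, we obtain on $G$
$$\sum_iF(\xi,\bar f+v_i,D\bar f+Dv_i)=QF(\xi,\bar f,D\bar f)+\sum_i\mathfrak F(Dv_i)+O\big(\omega^2(|Dv|^2+r^{-2}|v|^2)+|Dv|^3\big).$$
Here $\mathfrak F=\frac12F_{PP}$ is frozen at $q$ and at the $\mathbb R^n$ part of $P_x$. The same expansion holds for $w$, with the same first term. Off $G$ all integrands are bounded, and Lemma 7 controls the measure of that set.

It remains to identify $\mathfrak F$. In the frozen metric of $\Sigma$, let $\iota$ parametrize the frozen plane over $\mathbb R^m$. Decompose $(0,y)=\iota(Uy)+\nu(y)$, with $\nu(y)$ normal to that plane. Let $g_1,g_2$ be the Gram matrices of $\iota,\nu$. Perturbing the slope by $Y$ gives the Gram matrix
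$$(I+UY)^{\mathsf T}g_1(I+UY)+Y^{\mathsf T}g_2Y.$$
Therefore
$$\mathfrak F(Y)=\sqrt{\det g_1}\,\Big(\tfrac12|g_2^{1/2}Yg_1^{-1/2}|^2+\tfrac12\big[(\operatorname{tr}UY)^2-\operatorname{tr}((UY)^2)\big]\Big).$$
The square bracket is a combination of $2\times2$ minors of $Y$. Its integral is the same for $v$ and $w$, by Stokes' theorem for the classical $Q$-valued graphs of $v^\pm$ and $w^\pm$. Taking $A_x=g_1^{-1/2}$ and $B_x=g_2^{1/2}$ proves (8). ∎

**Lemma 11.** Let $\varepsilon_k\to0$, $x_k\in X_k$ and $\sigma(x_k)\le r_k\le1$. Suppose $t_k=h_k/r_k\to0$ and $r_k^{2-m}S_{x_k}(5r_k)=O(h_k^2)$. Then $u_k=u^{x_k}(r_k\,\cdot)/h_k$ subconverges in $L^2(B_5)$ to a centred map $u$. This map is locally Dir-minimizing in $B_1$, and $|Du_k|^2d\xi\rightharpoonup|Du|^2d\xi$ there.

*Proof.* We adapt the proof of [1, Proposition 6.4]. Let $u$ be a weak limit. The maps $t_ku_k$ are uniformly Lipschitz and tend to zero uniformly. For a.e. $s<1$, a subsequence has bounded energy on $\partial B_s$, and its traces converge in $L^2$.

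Let $v$ be a centred competitor for $u$ on $B_s$. By [1, Lemma 5.5], there is a centred Lipschitz map $v_\eta$ approximating its energy, trace and boundary energy within $\eta$. Shrink $v_\eta$ slightly and join it to $u_k$ across an annulus of width $\ell$, using [1, Lemma 5.4]. The resulting map $v_k$ satisfies $t_k\operatorname{Lip}v_k\le C$ for large $k$, with $C$ independent of $\eta,\ell$. Its energy on the annulus is at most $C_s(\ell+\eta/\ell)+o(1)$.

Apply (8). The rescaled cubic error is $t_k\int|Dv_k|^3$. It tends to zero inside the annulus, and also outside it by (9). On the annulus it is bounded by a constant times the energy. Letting $k\to\infty$, then $\eta\to0$, then $\ell\to0$ gives
$$\limsup_k\int_{B_s}|Du_k|^2\le\int_{B_s}|Dv|^2.$$
With lower semicontinuity, this gives convergence of the energies and minimality among centred maps. By [1, Proposition 6.3], $u$ is minimizing. ∎

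Let $\phi$ equal $1$ on $[0,\frac12]$, $2-2s$ on $[\frac12,1]$, and $0$ afterwards. Put $\psi=-\phi'$, and evaluate both at $|\xi|/r$. For $u=u^x$ define
$$D_x=\int\phi|Du|^2,\qquad H_x=\int\frac{\psi|u|^2}{|\xi|},\qquad I_x=\frac{rD_x}{H_x},\qquad N_x=\frac{rS_x(5r)}{H_x},$$
$$W_x=\frac1{H_x}\int\frac{\psi}{|\xi|}\,|Du\,\xi-I_xu|^2.$$
Then $I_x\le N_x$ and $N_x\ge c$.

**Lemma 12.** For each $M$ there is $M'$ with the following property. Let $x\in X$ and $R\le1$, suppose $N_x\le M$ on $[R/10,R]$, and let $\varepsilon$ be small depending on $M$. Then, for $\sigma(x)\le r\le s\le R$,
$$N_x(r)\le M',\qquad 2\int_r^sW_x\frac{dt}t\le I_x(s)-I_x(r)+o(1),\qquad I_x(r)\ge1-o(1).$$
Here $o(1)\to0$ as $\varepsilon\to0$, uniformly for fixed $M$.

*Proof.* Use the competitors $(1+t\phi)u$ and $u(\xi+t\phi\xi)$ in (8), with $t=\pm\omega(r)$. By (9), both first variations of the Dirichlet energy are $O(\omega S_x(5r))$. Put
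$$\mathsf E=r^{-1}\int\psi\sum_iu_i\cdot\partial_{|\xi|}u_i,\qquad \mathsf G=r^{-2}\int\psi|\xi||\partial_{|\xi|}u|^2.$$
The two variations and direct differentiation give
$$D=\mathsf E+O(\omega S_x(5r)),\qquad rD'=(m-2)D+2r\mathsf G+O(\omega S_x(5r)),\qquad rH'=(m-1)H+2r\mathsf E.$$
Since $HW=r^2\mathsf G-2Ir\mathsf E+I^2H$, it follows that
$$r(\log H)'=m-1+2I+O(\omega N),\qquad rI'=2W+O(\omega N^2). \tag{10}$$
The Poincaré inequality gives $N(r)\le C(1+I(10r))H(10r)/H(r)$.

Choose $M'>2M+2C(M+2)10^{m+2M+2}$, and suppose $N\le M'$ on $[r,R]$. Since $\int_0^1\omega\,dr/r=o(1)$, (10) gives $I\le M+1$ and $r(\log H)'\le m+2M+2$ on that interval. Hence $H$ stays positive and $N\le M'/2$ there. By continuity the bound extends down to $\sigma(x)$. Integrating (10) gives the second assertion.

For the third, suppose first that $\sigma(x)=0$. Then $H(r)\le Cr^{m+1}$. If $I<1-\eta$ at some radius and $\varepsilon$ is small, (10) gives $H(r)\ge cr^{m+1-\eta}$ as $r\to0$, which is impossible.

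If $\sigma=\sigma(x)>0$, it suffices to show that $I_x(\sigma)\ge1-o(1)$. Along any sequence with $\varepsilon\to0$, apply Lemma 11 at scale $4\sigma$ with $h^2=\tau(\sigma)\sigma^2$, as (9) permits. The limit is nonzero by Lemma 9, and has frequency at least $1$ at $0$ by Lemma 8(b). Its frequency at radius $\frac14$ is therefore at least $1$, and this is the limit of $I_x(\sigma)$. ∎

## 7. Packing the stopping balls

**Proposition 13.** For each $M$ there are $\varepsilon_M,C_M$ with the following property. Let $\varepsilon\le\varepsilon_M$ and $R\le1$. Let $Y\subset X$ be finite with $0<\operatorname{diam}Y\le R/1000$, and suppose $N_x\le M$ on $[R/10,R]$ for all $x\in Y$. If the balls $B_{r_x}(x)$ are disjoint and $r_x\ge\sigma(x)$, then
$$\sum_{x\in Y}r_x^{m-1}\le C_M(\operatorname{diam}Y)^{m-1}.$$

*Proof.* Constants in this proof may depend on $M$.

*Step 1: distance to a hyperplane.* Let $y\in Y$ and $r\le4\operatorname{diam}Y$, and suppose $B_r(y)$ contains two points of $Y$. We claim that some hyperplane $V$ satisfies
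$$\operatorname{dist}^2(x,V)\le Cr^2\overline W_x,\qquad \overline W_x:=\int_{20r}^{22r}W_x\frac{ds}s, \tag{11}$$
for all $x\in Y\cap B_r(y)$.

Let $A=B_{16r}(y)\setminus B_{13r}(y)$ and $\mathsf S=H_y(100r)/r$. Consider the nonnegative quadratic form on $\mathbb R^m$
$$\mathfrak q(v)=\min_{b\in\mathbb R}\int_A|Dw\,v-bw|^2.$$
For each $x$, choose $s\in[20r,22r]$ with $W_x(s)\le C\overline W_x$. The annulus defining $W_x(s)$ contains $A$, and $H_x(s)\le Cr\mathsf S$ by Lemma 12. Hence
$$\int_A|Dw(z)(z-x)-I_x(s)w(z)|^2dz\le Cr^2\mathsf S\,\overline W_x.$$
Let $x'\in Y\cap B_r(y)$ minimize $\overline W$. Subtracting the expressions for $x$ and $x'$ gives $\mathfrak q(x-x')\le Cr^2\mathsf S\overline W_x$. So (11) follows once the largest eigenvalue of $\mathfrak q$ is at least $c\mathsf S$.

Suppose this bound fails along a sequence with $\varepsilon,c\to0$. Lemma 11 at $(y,100r)$, normalized by $H_y(100r)$, gives a nonzero minimizer $u$. On the limit annulus, there is a constant vector $\mathbf b$ with
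$$\nabla|u|=\mathbf b|u|,\qquad |Du|^2=|\mathbf b|^2|u|^2.$$
The optimal scalars stay bounded because $u$ does not vanish on that annulus.

The first identity gives $\Delta|u|^2=4|\mathbf b|^2|u|^2$, whereas the outer variation gives $\Delta|u|^2=2|Du|^2$. So $\mathbf b=0$. An outer variation with a cutoff whose gradient is supported in the annulus then gives $Du=0$ on the inner ball. This contradicts $I_y(4r)\ge1-o(1)$.

*Step 2: compactness.* Suppose the proposition fails. Then there is a sequence with $\varepsilon_k\to0$ for which the quantities $\mathfrak M_k$ of (3) tend to infinity. Choose balls $B_{r_k}(y_k)$ attaining half the supremum. Lemmas 11 and 12 at scale $10r_k$ give a nonzero limit minimizer $u$.

Restrict $\mu_k=\sum r_x^{m-1}\delta_x$ to $B_{r_k}(y_k)$, rescale, and divide by $\mathfrak M_k$. The limit $\nu$ is nonzero. It satisfies $\nu(B_s(z))\le Cs^{m-1}$, since single atoms contribute only $O(1/\mathfrak M_k)$.

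Every $z\in\operatorname{spt}\nu$ is a limit of atoms whose rescaled radii tend to zero. By Lemma 12, $u$ has frequency at least $1$ at $z$. By (P5), it is exactly $1$ at $\mathcal H^{m-1}$-a.e. such $z$.

Suppose it is $1$ at $z$, and fix a small $\eta>0$. Choose $s$ so that the frequency of $u$ at $(z,s)$ is less than $1+\eta$. In rescaled units, $I_x(s)\le1+2\eta$ for all atoms in a small ball $B_{s'}(z)$ and all large $k$. Lemma 12 gives $\int_{r_x}^sW_x\,dr/r\le2\eta$. Take $s'\ll s$. By (11) and Lemma 1, the rescaled measures $\mu_k(B_{s'}(z))$ are bounded, so $z\notin\operatorname{spt}\nu$.

Thus $\operatorname{spt}\nu$ is $\mathcal H^{m-1}$-null, contradicting (★). ∎

**Corollary 14.** Let $\varepsilon\le\varepsilon_M$, $R\le1$, $s\le R/2000$ and $B_s(y)\subset B_1$. Suppose $N_x\le M$ on $[R/10,R]$ for $x\in X\cap B_s(y)$. Let $\mu$ be a counting measure of mesh $t\le1$. Suppose $M_\mu\ge1$ and $\mu(\mathbf B_{\theta r}(q))\le M_\mu r^{m-1}$ for all slow balls $\mathbf B_r(q)\subset\mathbf B_{R_0}$ with $r\ge t$. Then
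$$\mu(\mathbf C_s(y))\le C_MM_\mu\,(s+t+\sup\sigma)^{m-1}.$$

*Proof.* Give each projected atom $x$ the radius $r_x=\max(\sigma(x),t)$. Choose a disjoint subfamily whose doubled balls cover all projected atoms. The atoms over $B_{2r_x}(x)$ lie in $\mathbf B_{6r_x}(q)$. Their measure is at most $CM_\mu r_x^{m-1}$: this is trivial if $r_x=t$, and follows from Lemma 9 otherwise. If the subfamily has at least two balls, apply Proposition 13. If it has one, use $r_x\le t+\sup\sigma$. ∎

## 8. Uniform bounds

**Proposition 15.** There are $\delta\in(0,1)$ and $C$ such that every slow, $\delta$-pinched ball satisfies $\mu(\mathbf B_{\theta r}(q))\le Cr^{m-1}$ for every counting measure of mesh $t\le r$.

*Proof.* Otherwise there are minimizers $T_k$, numbers $\delta_k\to0$, and counting measures $\mu_k$ of mesh $t_k$ such that
$$M_k=\sup r^{1-m}\mu_k(\mathbf B_{\theta r}(q))\to\infty.$$
The supremum is over slow $\delta_k$-pinched balls with $r\ge t_k$, and each $M_k$ is finite. Rescale a ball attaining half the supremum to $\mathbf B_{R_0}$. Then $t_k\to0$, and $M_k^{-1}\mu_k\llcorner\mathbf B_{\theta R_0}$ converges to a measure $\nu\ne0$.

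We show that $\nu$ has finite upper $(m-1)$-density and $\mathcal H^{m-1}$-null support, contradicting (★). Proposition 4 and a diagonal argument give the following criterion.

> (†) Suppose that, for some small $s>0$, $\limsup\mathscr R(q_k,s)<\eta_0$ along every subsequence of points $q_k\in\Gamma(T_k)$ tending to $z$. Then $z\notin\operatorname{spt}\nu$.

*Nonflat case.* The measure $\nu$ is supported on the spine of the limit cone. Let $q_k\in\Gamma(T_k)$ tend to $z\in\operatorname{spt}\nu$. Then $E(q_k,s)$ tends to a positive constant independent of $s$. So $\mathbf B_s(q_k)$ is eventually slow, and $\nu(\mathbf B_{\theta s/2}(z))\le s^{m-1}$ for small $s$.

If the spine has dimension at most $m-2$, it is $\mathcal H^{m-1}$-null. Otherwise the cone is an open book, $\mathscr R(q_k,s)\to0$, and (†) applies at every point.

*Flat case.* Slowness gives $E(0,R_0)\ge c(\theta)a_k^\alpha$, so $a_k^2=o(E(0,R_0))$. We can therefore choose coordinates in which (F$_{\varepsilon_k}$) holds with $\varepsilon_k\to0$ and $E_0\le CE(0,R_0)$.

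By Lemma 8(a), heights are $O(E_0^{1/2})$. So the error in Lemma 7 at $(0,8)$ is $o(E_0)$. By Lemmas 2 and 11, $E_0^{-1/2}\hat f$ converges strongly in $W^{1,2}_{\rm loc}(B_1)$ to $v\oplus u$. Here $v$ is harmonic with bounded energy and $u$ is a centred minimizer. Both take values in $\mathbb R^n$, since $a_k=o(E_0^{1/2})$.

If $u\equiv0$, then $E(0,\theta R_0)\le(C\theta^2+o(1))E(0,R_0)$. This contradicts slowness once $C\theta^2<\theta^\alpha$ and $\theta R_0<\frac14$. This fixes $\theta$, and shows that $u\not\equiv0$.

Since $u$ vanishes on no annulus, there is $M$ with $N_x\le M$ on $[\frac1{100},\frac1{10}]$ for all $x\in X_k\cap B_{1/2}$ and large $k$. Corollary 14, with $M_\mu=M_k$, shows that $\nu$ has finite upper density.

By Lemma 8(b), $\operatorname{spt}\nu$ lies in the zero set of $u$. By (P5), it remains to verify (†) at a zero $y$ where some tangent function is linear on each side of a hyperplane.

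Let $q_k\to y$. Allard's height bound on arbitrarily small balls, together with the continuity of $v\oplus u$, shows that the height of $q_k$ divided by $E_0^{1/2}$ tends to $v(y)$. Put
$$h(s)^2=s^{-m-2}\int_{B_s(y)}|u|^2.$$
Then $\liminf e(q_k,s)/E_0\ge h(s)^2$. Since the frequency is $1$, we have $s=o(h(s))$ as $s\to0$.

Along the radii $s$ defining the tangent function, add that function, suitably normalized, to the affine part of $v$ at $y$. This gives a map $L_s$ whose graph is an open book, with
$$s^{-m-2}\int_{B_s(y)}\mathcal G(v\oplus u,L_s)^2=o(h(s)^2).$$
Use the graph of $E_0^{1/2}L_s$ as a competitor for $b(q_k,s)$. Moving it into $q_k+T_{q_k}\Sigma_k$, with spine through $q_k$, displaces it by $o(E_0^{1/2})$. We obtain $\limsup b(q_k,s)/E_0=o(h(s)^2)$. Thus (†) holds for a small $s$. ∎

**Proposition 16.** Let $T_k\to T$ be minimizers in manifolds $\Sigma_k\to\Sigma$, converging in $C^2$ with a common bound $a$. If $z\in\operatorname{Sing}T$ and $\Theta(T,z)<Q+\delta$, then
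$$\limsup_k\mathcal P(\Gamma(T_k)\cap\mathbf B_r(z))<\infty\qquad\text{for some }r>0.$$

*Proof.* Otherwise, along a subsequence, these quantities tend to infinity for every $r$. In particular there are $q_k\in\Gamma(T_k)$ tending to $z$, and $z\in\Gamma(T)$. By monotonicity, a fixed small ball about $z$ is $\delta$-pinched for $T_k$ for all large $k$.

Suppose $T$ has arbitrarily small slow balls $\mathbf B_r(z)$. For each of them, $\mathbf B_r(q_k)$ is eventually slow for $T_k$. This contradicts Proposition 15.

Hence $E(z,\theta r)\le\theta^\alpha(E(z,r)+(ar)^\alpha)$ for all small $r$. Iteration gives $E(z,r)=O(r^{\alpha'})$ for every $\alpha'<\alpha$. So $z$ is a flat point of density $Q$, and (2) applies.

Choose $\varepsilon_j\to0$ and $R_j\to0$ such that $T$, centred at $z$ and dilated by $1/R_j$, satisfies (F$_{\varepsilon_j/2}$). Choose a radius $r_i\le R_j^2$ from (2) and put $s_j=r_i/R_j$, so that $r_i\ge s_j^2$. For $k=k(j)$ sufficiently large, the current $T_k$, centred at $q_k$, dilated by $1/R_j$ and slightly rotated, has three properties:

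1. It satisfies (F$_{\varepsilon_j}$).
2. It has mass at least $cs_j^m$ in $\mathbf B_{s_j}$ at vertical distance greater than $s_j^{2J}$ from the graph of $\boldsymbol\eta\circ\hat f$.
3. It satisfies $\mathcal P(\Gamma\cap\mathbf B_{s_j/j})\ge j$.

Property 2 follows from (2), the Arzelà–Ascoli theorem, and lower semicontinuity of mass on open sets.

If $\sigma(0)\ge s_j$, Lemma 9 and Proposition 15 contradict property 3 for large $j$. So $\sigma(0)<s_j$. Lemma 5 and property 2 now give $S_0(2s_j)\ge cs_j^{m+4J}$, while $S_0\le C$ at radii of order one.

By pigeonholing over the radii $4s_j10^l$, there is $r\in[4s_j,1]$ with
$$0<S_0(5r)\le C(J)\,S_0(r/2).$$
Apply Lemma 11 at these radii with $h^2=r^{2-m}S_0(5r)$. The limit minimizer is nonzero. Hence $N_x\le M$ on $[r/100,r/10]$ for $x\in X\cap B_{r/10}$, with $M$ independent of $j$. Corollary 14 and Proposition 15 then bound $\mathcal P(\Gamma\cap\mathbf C_{r/20000}(0))$ independently of $j$. This contradicts property 3. ∎

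## 9. Proofs of the theorems

**Proof of Theorem A.** Apply Proposition 16 to the constant sequence. This gives $\mathcal P(\Gamma\cap U)<\infty$. Since $\mathcal H^{m-1}(\operatorname{Sing}T\setminus\Gamma)=0$, (1) follows. Flat points have density at most $Q$, so they are covered.

The set $Z$ is closed by upper semicontinuity of the density. Minimizing cones invariant in $m-1$ directions have density at most $Q$. By compactness, $Z$ is therefore locally contained in a quantitative stratum $S^{m-2}_\epsilon$: no small ball centred on $Z$ is $\epsilon$-close to such a cone. Naber and Valtorta [15] proved that these strata are $(m-2)$-rectifiable with locally finite $\mathcal H^{m-2}$ measure. ∎

**Proof of Theorem B.** We first prove a Liouville statement, related to the splitting theorem in [4].

*Claim. Let $T_\infty$ be an entire minimizer in $\mathbb R^{m+1}$ whose mass ratios are bounded by a number less than $Q\Theta_m$. If it has a regular point of multiplicity $Q$, then it is a hyperplane of multiplicity $Q$.*

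Let $\Lambda$ be the corresponding component of the regular set. Points of $\overline\Lambda\setminus\Lambda$ are singular, and (1) fails at them because $\Lambda\subset\Gamma$. By Theorem A they form an $\mathcal H^{m-1}$-null set. Cutting off around this set, using the mass ratio bound, shows that $\Lambda$ is a cycle mod $2$.

So $T_\infty=Q\Lambda+T'$ is a sum of cycles mod $2Q$ whose masses add. Both summands are minimizing, and $\Lambda$ is minimizing mod $2$. Thus $\Lambda$ bounds a perimeter minimizer. Its density at infinity is less than $\Theta_m$, so $\overline\Lambda$ is a hyperplane.

Suppose $T'\ne0$. A blow-down of $T_\infty$ is then a minimizing cone with varifold $Q\pi+V$, where $V\neq0$ is a stationary integral cone. On $\operatorname{spt}V\cap\pi$ the total density is at least $Q+1$, so this set is $\mathcal H^{m-1}$-null. By the same cutoff argument, the part of $V$ in either open half-space is stationary. Testing it with $\zeta(|z|)\mathbf n$, where $\mathbf n\perp\pi$ and $\zeta$ is a decreasing cutoff, shows that it vanishes. Hence $V=0$, a contradiction. This proves the claim.

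By Theorem A it suffices to treat a point $z_0$ with $Q+\delta\le\Theta(T,z_0)<Q\Theta_m$. Call a ball *heavy* if its mass ratio exceeds $Q+\delta/2$. Small balls about $z_0$ are heavy. If (1) fails, there are counting measures $\mu_k$ of mesh $t_k$ with
$$M_k=\sup r^{1-m}\mu_k(\mathbf B_{r/2}(z))\to\infty,$$
where the supremum is over heavy balls $\mathbf B_r(z)\subset\mathbf B_{1/k}(z_0)$ with $r\ge t_k$.

Rescale a ball attaining half the supremum to $\mathbf B_1$. The meshes tend to zero, and $M_k^{-1}\mu_k\llcorner\mathbf B_{1/2}\to\nu\ne0$. The currents converge to an entire minimizer $T_\infty$ with mass ratios at most $\Theta(T,z_0)$. By heaviness, $T_\infty$ is not a hyperplane of multiplicity $Q$. By the claim, it has no regular point of multiplicity $Q$.

Points of density less than $Q$ are not limits of points of $\Gamma$. So Proposition 16 shows that $\operatorname{spt}\nu\subset Z(T_\infty)$, which is $\mathcal H^{m-1}$-null. Each small ball centred on $Z(T_\infty)$ is eventually heavy, so $\nu$ has finite upper density. This contradicts (★) and proves (1).

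If $m\le6$, then $T$ is regular off $\Gamma$, where it is a minimizing integral hypersurface. Hence $\operatorname{Sing}T\subset\Gamma$, and a finite covering completes the proof. ∎

**Proof of Theorem C.** Work on a ball and subtract the harmonic average. If the resulting centred minimizer $u$ is zero, there are no singular points. Otherwise let $X$ be the set of points of frequency at least $1$.

The proof of Proposition 13 uses the current only through Lemmas 11 and 12. For exact minimizers these hold with $\omega=\sigma=0$ and $A_x,B_x$ the identity. Compactness comes from (P5), (10) holds without error terms, and the lower frequency bound holds by the definition of $X$.

Since $u$ vanishes on no annulus, $N_x$ is locally bounded on a fixed interval $[R/10,R]$. Taking $r_x=t/2$ shows that $\mathcal P$ is finite on compact subsets of $X$. By (P5), the other zeros of $u$ form an $\mathcal H^{m-1}$-null set. Off its zero set, $u$ is a classical $Q$-valued minimizer, whose singular set has dimension at most $m-2$ [1, §10]. ∎
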